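\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{label=(\arabic*)}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{defin}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\HH}{\mathcal H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Isolation theorems with weak curvature bounds]{Isolation theorems for manifolds with critical integral and macroscopic curvature bounds}
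\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gromov's isolation theorem says that a closed manifold with a lower Ricci curvature bound and small enough volume has zero simplicial volume.

We prove its scale invariant form. If a closed $n$-manifold satisfies $\int\Ric_-^{n/2}\leq\eps(n)$, then it is covered by $n$ open sets carrying virtually nilpotent subgroups of its fundamental group, so its simplicial volume and minimal volume entropy vanish. We deduce this from a macroscopic isolation theorem, in which the Ricci bound is replaced by an arbitrary upper bound on the volumes of unit balls in the universal cover. We also obtain a Hurwitz type bound for isometry groups and a macroscopic almost flat theorem for aspherical manifolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec-1}

Gromov \cite{Gr82} proved two basic results on the simplicial volume $\|M\|$ of a closed $n$-manifold with $\Ric\geq-(n-1)$. The first is the linear inequality $\|M\|\leq C(n)\vol(M)$. The second is the isolation theorem.

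\begin{theorem}[\cite{Gr82}]\label{thm-gromov}
There is $\eps(n)>0$ such that if a closed $n$-manifold $(M,g)$ has $\Ric_g\geq-(n-1)$ and all its unit balls have volume at most $\eps(n)$, then $\|M\|=0$.
\end{theorem}

The second result is not a consequence of the first, because for $n\geq4$ the positive simplicial volumes of closed $n$-manifolds accumulate at zero (Heuer--L\"oh \cite{HL}). Its proof produces an open cover of multiplicity at most $n$ whose members carry amenable subgroups of $\pi_1(M)$. By the generalized Margulis lemma of Kapovitch--Wilking \cite{KW}, these subgroups can be taken virtually nilpotent.

The pointwise Ricci bound has been weakened in two directions. One is to assume an integral bound, and the question of what a small scale invariant $L^{n/2}$-norm of curvature implies for the topology goes back to Gromov. Gallot \cite{Ga} extended the linear inequality to integral Ricci bounds, and a recent preprint \cite{OAI} proves it with an integral of the scalar curvature. Yang \cite{Ya} obtained collapsing structures when the full curvature tensor is also controlled in $L^p$ for some $p>n/2$. The volume comparison of Petersen--Wei \cite{PW} likewise needs $p>n/2$.

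The other direction is to assume only an upper bound on
\[
V(M,g):=\sup_{x\in\widetilde M}\vol(B_1(x)),
\]
where $\widetilde M$ is the Riemannian universal cover. In the terminology of Guth \cite{Gu10}, this is a lower bound on the macroscopic scalar curvature. Extending work of Guth \cite{Gu11}, Braun--Sauer proved the linear inequality in this setting (see also Alpert \cite{Al}).

\begin{theorem}[\cite{BrS}]\label{thm-BS}
For each $V>0$ there is $C=C(n,V)$ such that any closed oriented $n$-manifold with $V(M,g)\leq V$ satisfies $\|M\|\leq C\vol(M,g)$. If $M$ is aspherical, its $\ell^2$-Betti numbers obey the same bound.
\end{theorem}

To our knowledge, it has been open under both hypotheses whether the isolation theorem holds. In the macroscopic setting, vanishing was known when $V$ is below a dimensional constant \cite{BrS}. Volume thresholds were also known under assumptions of uniform exponential growth on subgroups of $\pi_1(M)$, by Sabourau \cite{Sab} and Babenko--Sabourau \cite{BaS}. Here we prove both isolation theorems, with no assumption on $\pi_1(M)$. We use the following terminology.

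\begin{definition}\label{def-rank}
For a group $\Gamma$, let $\rank(\Gamma)$ be its Hirsch length if $\Gamma$ is finitely generated and virtually nilpotent, and $\infty$ otherwise. Let $G$ be a discrete group of isometries of a complete manifold $X$. The \emph{rank} of an open set $U\subset X/G$ is the supremum of the ranks of the stabilizers in $G$ of the components of the preimage of $U$. A closed $n$-manifold $M=\widetilde M/\pi_1(M)$ has a \emph{nilpotent cover} if it is the union of $n$ open sets of finite rank.
\end{definition}

These sets may be disconnected or empty. For $U\subset M$, the stabilizers above are the images in $\pi_1(M)$ of the fundamental groups of the components of $U$. Let $\Ric_-\geq0$ be the negative part of the lowest eigenvalue of the Ricci tensor. Our first main result is the isolation theorem at the critical exponent.

\begin{theorem}\label{thm-critical}
For each $n\geq3$ there is $\eps(n)>0$ such that if a closed $n$-manifold $(M,g)$ satisfies
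\[
\int_M\Ric_-^{n/2}\,d\vol_g\leq\eps(n),
\]
then $M=U_1\cup\dots\cup U_n$ for open sets with $\rank(U_k)\leq k$. In particular, $M$ has a nilpotent cover and $\|M\|=0$.
\end{theorem}

There is no assumption on the volume, the diameter or the Sobolev constant. The theorem applies in particular whenever $\int_M|Rm|^{n/2}$ is small. It is deduced from our second main result, which is local and allows non-free actions.

\begin{theorem}[Macroscopic isolation]\label{thm-macro}
For integers $n\geq2$ and $m\geq1$ there is $\eps(n,m)>0$ with the following property. Let $X$ be a complete $n$-manifold, $G\leq\Iso(X)$ a discrete group, $\pi:X\to X/G$ the projection and $K\subset X/G$ a compact set. Suppose that
\begin{equation}\label{eq-thin}
\vol\big(B_1(\pi(x))\big)^m\cdot\vol\big(B_1(x)\big)^n\leq\eps(n,m)\qquad\text{for all }x\in\pi^{-1}(K).
\end{equation}
Then $K\subset U_1\cup\dots\cup U_n$, where each $U_k$ is open, has rank at most $k+m-1$, and has components of diameter at most $1$.
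\end{theorem}

Take $X=\widetilde M$, $K=M$ and $m=1$. If $V(M,g)\leq V$ and all unit balls of $M$ have volume at most $\eps(n,1)V^{-n}$, then $M$ has a nilpotent cover. By Bishop's inequality, this contains Theorem \ref{thm-gromov}.

\begin{corollary}\label{cor-vanishing}
Let $(M,g)$ be a closed $n$-manifold which satisfies the assumption of Theorem \ref{thm-critical}, or satisfies \eqref{eq-thin} at every point of $X=\widetilde M$. Then the simplicial volume and the minimal volume entropy of $M$ vanish. If $M$ is aspherical, so do all its $\ell^2$-Betti numbers.
\end{corollary}

The two main theorems are linked by a conformal change of metric.

\begin{theorem}\label{thm-conformal}
For each $n\geq3$ there is $V_n>0$ such that for any closed $n$-manifold $(M,g)$ and any $\delta>0$, there is an $\Iso(M,g)$-invariant metric $\hat g$ conformal to $g$ with
\[
V(M,\hat g)\leq V_n\qquad\text{and}\qquad\vol(M,\hat g)\leq\int_M\Ric_-^{n/2}\,d\vol_g+\delta .
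\]
\end{theorem}

Applying Theorem \ref{thm-macro} to quotient orbifolds gives a bound of Hurwitz type.

\begin{corollary}\label{cor-hurwitz}
Let $M$ be a closed $n$-manifold, $n\geq3$, which has no nilpotent cover; for instance, suppose $\|M\|>0$. Then for every metric $g$ on $M$,
\[
|\Iso(M,g)|\leq C(n)\min\Big\{V(M,g)^n\vol(M,g),\ \int_M\Ric_-^{n/2}\,d\vol_g\Big\}.
\]
\end{corollary}

Theorem \ref{thm-macro} has a converse, so the existence of a nilpotent cover can be recognized from volumes alone.

\begin{theorem}\label{thm-equivalent}
For a closed $n$-manifold $M$, $n\geq2$, the following are equivalent:
\begin{enumerate}
\item $M$ has a nilpotent cover;
\item there are $A>0$ and metrics $g_i$ such that $\vol(M,g_i)\to0$ and $V(M,g_i)\leq\vol(M,g_i)^{-A}$;
\item there are $m\geq1$ and a metric $g$ with $\vol(M,g)^m\,V(M,g)^n\leq\eps(n,m)$.
\end{enumerate}
\end{theorem}

Finally, for aspherical manifolds Gromov's almost flat theorem \cite{Gr78} also has a macroscopic form.

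\begin{theorem}\label{thm-almostflat}
There is $\eps(n)>0$ such that any closed aspherical $n$-manifold with $\diam(M,g)\cdot V(M,g)\leq\eps(n)$ is homeomorphic to an infranilmanifold.
\end{theorem}

Our starting point is the method used by Qian \cite{Qi}, building on Zamora \cite{Za} and Zamora--Zhu \cite{ZZ}, to study almost homogeneous spaces with Ricci curvature bounds. There, the theorem of Breuillard--Green--Tao \cite{BGT} turns a group with very dense orbits into a nilpotent lattice, whose rank is then bounded by the dimension. Without volume doubling this fails at a general point (Remark \ref{rem-margulis}), but we need it at only one point. If the desired cover does not exist, the minimal separating sets of Papasoglu \cite{Pa} and Nabutovsky \cite{Na} locate a point at which $X/G$ is non-collapsed up to the scales where the rank of the local group jumps. Counting orbit points there contradicts \eqref{eq-thin}. For Theorem \ref{thm-conformal}, we adapt the entropy estimates of Bamler \cite{Ba} for Ricci flows to a time change of the kind studied in \cite{HS,CMT}.

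We do not construct $F$-structures, and we do not know whether $\Ric_-$ can be replaced by the negative part of the scalar curvature in Theorem \ref{thm-critical}.

Section \ref{preliminaries} collects the tools that we need. Theorem \ref{thm-macro} is proved in Section \ref{sec-3}, and Theorems \ref{thm-conformal} and \ref{thm-critical} in Section \ref{sec-4}. The remaining statements are proved in Section \ref{sec-5}.

\section{Preliminaries}\label{preliminaries}

Manifolds are smooth and connected, and balls are open. The letters $c$ and $C$ denote positive constants that may change from line to line.

\subsection{Growth and rank of groups}

We use the following form of the structure theorem for approximate groups; see \cite[Corollaries 11.2 and 11.5]{BGT}.

\begin{theorem}[\cite{BGT}]\label{thm-BGT}
For each $h\geq1$ there is an integer $C=C(h)$ with the following property. Let $\Gamma$ be generated by a finite symmetric set $S\ni1$, and suppose $|S^\ell|\leq\ell^h|S|$ for some $\ell\geq C$. Then there are a subgroup $\Gamma_1\leq\Gamma$ of index at most $C$ and a finite normal subgroup $N\trianglelefteq\Gamma_1$ such that $\Gamma_1/N$ is nilpotent of step at most $C$.
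\end{theorem}

Sharper forms of the next lemma are due to Tessera--Tointon \cite{TT}. We give a proof of the version that we need.

\begin{lemma}\label{lem-growth}
For each integer $h\geq1$ there is $c(h)>0$ such that if $\Gamma$ is generated by a finite symmetric set $S\ni1$ and $h\leq\rank(\Gamma)\leq\infty$, then $|S^\ell|\geq c(h)\,\ell^h|S|$ for all $\ell\geq1$.
\end{lemma}

\begin{proof}
All constants depend only on $h$. We may assume that $\ell$ is large and that $|S^\ell|\leq\ell^h|S|$. Take $\Gamma_1$ and $N$ from Theorem \ref{thm-BGT}, and enlarge the finite group $N$ so that $\Gamma_1/N$ is torsion free. The group $\Gamma_1$ is generated by $\Gamma_1\cap S^{2C}$.

The rational Mal'cev Lie algebra of $\Gamma_1/N$ has dimension at least $h$. It has a basis adapted to its lower central series which consists of logarithms of iterated commutators $g_1,g_2,\dots$ of these generators, listed with the longest commutators first. All $g_i$ lie in $S^L$ for some $L=L(h)$. The first $i$ basis vectors span an ideal. The corresponding subgroups of $\Gamma_1$ form a chain
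\[
N=H_0\trianglelefteq H_1\trianglelefteq\dots\trianglelefteq H_h,\qquad H_i/H_{i-1}\cong\Z,\qquad g_i\in H_i\setminus H_{i-1}.
\]

Put $A_i=S^{2^{h+1-i}L}\cap H_i$, so that $S^2\cap H_h\subset A_h$ and $A_i^2\cap H_{i-1}\subset A_{i-1}$. Let $a$ be the number of left cosets of $H_h$ that meet $S$. Let $a_i$ be the size of the image of $A_i$ in $H_i/H_{i-1}$; then $a_i\geq2$. If a finite symmetric set $A$ meets exactly $b$ left cosets of a subgroup $H$, then
\[
|A|\leq b\,|A^2\cap H|\qquad\text{and}\qquad|AB|\geq b\,|B|\quad\text{for }B\subset H.
\]
The first inequality gives $|S|\leq a\,a_h\cdots a_1|A_0|$. The image of $A_i^j$ in $H_i/H_{i-1}\cong\Z$ has at least $j(a_i-1)+1\geq ja_i/2$ elements. So the second inequality gives
\[
|S\,A_h^j\cdots A_1^j\,A_0|\geq(j/2)^h\,a\,a_h\cdots a_1|A_0|\geq(j/2)^h|S|.
\]
The set on the left lies in $S^{C'j}$ for some $C'=C'(h)$. Now take $j=\lfloor\ell/C'\rfloor$.
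\end{proof}

\subsection{Discrete groups of isometries}

Let $X$, $G$ and $\pi$ be as in Theorem \ref{thm-macro}. For $x\in X$, define the finite symmetric sets
\[
S_x(r)=\{\gamma\in G:\ d(\gamma x,x)\leq r\}.
\]

\begin{lemma}\label{lem-count}
Let $p=\pi(x)$ and $r,R>0$.
\begin{enumerate}
\item The stabilizer of the component of $\pi^{-1}(B_r(p))$ containing $x$ is generated by the elements $\gamma$ with $d(\gamma x,x)<2r$.
\item $|S_x(R)|\vol(B_r(p))\leq\vol(B_{R+r}(x))$.
\item $\vol(B_r(x))\leq|S_x(2r)|\vol(B_r(p))$.
\item If $R\geq r$ and $\rank\langle S_x(r)\rangle\geq h$, then $|S_x(R)|\geq c(h)(R/r)^h|S_x(r)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The preimage in (1) is the union of the connected sets $B_r(\gamma x)$, and $B_r(\gamma x)$ meets $B_r(x)$ exactly when $d(\gamma x,x)<2r$. This gives (1).

Almost every point of $B_r(p)$ has a lift $y\in B_r(x)$ with trivial stabilizer. The points $\gamma y$ with $\gamma\in S_x(R)$ are distinct and lie in $B_{R+r}(x)$. If $\gamma y\in B_r(x)$, then $\gamma\in S_x(2r)$. Integrating the number of lifts over $B_r(p)$ gives (2) and (3).

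Finally, (4) is Lemma \ref{lem-growth} with $\ell=\lfloor R/r\rfloor$, since $S_x(r)^\ell\subset S_x(R)$.
\end{proof}

We define the Hausdorff measure $\HH^k$ by sums of $k$-th powers of diameters, with no normalizing constant; $\HH^0$ is the counting measure. On $X/G$ we have $\HH^n=C(n)\vol$. Write $\Sigma_t(p)=\{d(p,\cdot)=t\}$. For a Borel set $A\subset X/G$ and $k\geq1$, Eilenberg's inequality \cite[2.10.25]{Fe} reads
\begin{equation}\label{eq-coarea}
\int^*_{(0,\infty)}\HH^{k-1}(A\cap\Sigma_t(p))\,dt\leq\HH^k(A),
\end{equation}
where $\int^*$ is the upper integral.

\subsection{Amenable covers and aspherical manifolds}

Virtually nilpotent groups are amenable, so the following theorem of Gromov and Sauer applies to nilpotent covers.

\begin{theorem}[\cite{Gr82,Sau}]\label{thm-amenable}
Suppose that a closed $n$-manifold $M$ has a cover of multiplicity at most $n$ by connected open sets whose fundamental groups have amenable image in $\pi_1(M)$. Then $\|M\|=0$. If $M$ is aspherical, all its $\ell^2$-Betti numbers vanish.
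\end{theorem}

We also need two facts on aspherical manifolds. The first is due to Guth and the second was observed by Kapovitch (see also \cite[Theorem 4.2]{Qi}).

\begin{theorem}[\cite{Gu11,Ka}]\label{thm-aspherical}
Let $(M,g)$ be a closed aspherical $n$-manifold.
\begin{enumerate}
\item For each $r>0$ there is $x\in\widetilde M$ with $\vol(B_r(x))\geq c(n)r^n$.
\item If $\pi_1(M)$ is virtually nilpotent, then $M$ is homeomorphic to an infranilmanifold.
\end{enumerate}
\end{theorem}

\subsection{The weighted heat semigroup}\label{subsec-heat}

Let $(M,g)$ be closed and $f\in C^\infty(M)$, and lift both to $\widetilde M$. Let $L=\Delta-\langle\nabla f,\nabla\cdot\rangle$ and $P_t=e^{tL}$. We write
\[
P_t\phi(x)=\int_{\widetilde M}q_t(x,y)\phi(y)\,dy,
\]
where $dy$ is the \emph{Riemannian} volume. The kernel is smooth, positive and invariant under deck transformations. It satisfies $\int q_t(x,y)\,dy=1$ and $(\partial_t-L_x)q_t=0$.

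Since $M$ is compact, $q_t$ has two-sided Gaussian bounds on compact time intervals in $(0,\infty)$ \cite{SC}. By interior parabolic estimates, its derivatives and $|\nabla_xq_t|^2/q_t$ have Gaussian upper bounds. These bounds depend on $(M,g,f)$, and we use them only to differentiate under the integral sign and to integrate by parts.

The quantitative input consists of the reverse Poincar\'e inequality and the log-Harnack inequality; see \cite[Sections 4.7 and 5.6]{BGL} and \cite{Wa}.

\begin{theorem}[\cite{BGL,Wa}]
If $\Ric+\Hess f\geq-g$, then
\begin{align}
|\nabla P_t\phi|^2&\leq\frac{P_t(\phi^2)-(P_t\phi)^2}{1-e^{-2t}}&&\text{for }\phi\in C_c^\infty(\widetilde M),\label{eq-poincare}\\
P_t(\log\phi)(x)&\leq\log P_t\phi(x')+\frac{d(x,x')^2}{2(1-e^{-2t})}&&\text{for bounded }\phi>0.\label{eq-harnack}
\end{align}
\end{theorem}

\section{Nilpotent covers of macroscopically collapsed spaces}\label{sec-3}

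In this section we prove Theorem \ref{thm-macro}. We keep its notation and put $h_k=k+m-1$. For $x\in X$ and $1\leq k\leq n$, define
\[
r_k(x)=\sup\{r\in(0,\tfrac12]:\ \rank\langle S_x(r)\rangle\leq h_k\}.
\]
For small $r$, the set $S_x(r)$ is the finite stabilizer of $x$. Hence $0<r_1(x)\leq\dots\leq r_n(x)\leq\frac12$.

A subset of $X/G$ is called \emph{$k$-small} if it lies in an open set of diameter at most $1$ and rank at most $h_k$. Note that the rank does not increase when we pass to a subgroup or to an open subset.

\begin{lemma}\label{lem-radii}
The ball $B_{r_k(x)/2}(\pi(x))$ is $k$-small. If $r_k(x)<\frac12$, then $\rank\langle S_x(r_k(x))\rangle\geq h_k+1$.
\end{lemma}

\begin{proof}
The numbers $d(\gamma x,x)$ form a closed discrete set. So $\{\gamma:d(\gamma x,x)<r_k(x)\}$ equals $S_x(r)$ for some $r<r_k(x)$, and the first claim follows from Lemma \ref{lem-count} (1). Also $S_x(r)=S_x(r_k(x))$ for $r$ slightly larger than $r_k(x)$, which gives the second.
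\end{proof}

The next proposition finds the point at which we will count orbits. Its proof is the argument of Papasoglu \cite{Pa} and Nabutovsky \cite{Na}, with a different notion of smallness in each dimension. Related variants appear in \cite{Sab,Al}.

\begin{proposition}\label{prop-point}
Suppose that $K$ has no cover as in the conclusion of Theorem \ref{thm-macro}. Then there is $x\in\pi^{-1}(K)$ with
\[
\vol\big(B_{1/2}(\pi(x))\big)\geq c(n)\,r_1(x)\cdots r_n(x).
\]
\end{proposition}

\begin{proof}
Let $Z\subset X/G$ be compact. We say that a compact set $Y\subset Z$ is \emph{$k$-separating} in $Z$ if $Z\setminus Y$ is a disjoint union of finitely many relatively open $k$-small sets.

If $\HH^k(Z)<\infty$, there is such a $Y$ with $\HH^{k-1}(Y)<\infty$. Indeed, by Lemma \ref{lem-radii} and \eqref{eq-coarea}, we can cover $Z$ by finitely many $k$-small balls $B_{t_j}(p_j)$ with $\HH^{k-1}(Z\cap\Sigma_{t_j}(p_j))<\infty$. Let $Y=\bigcup_jZ\cap\Sigma_{t_j}(p_j)$, and partition $Z\setminus Y$ according to the first ball that contains a given point.

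Fix $\eta>0$. Inductively choose compact sets
\[
K=Z_n\supset Z_{n-1}\supset\dots\supset Z_0
\]
such that $Z_{k-1}$ is $k$-separating in $Z_k$, and $\HH^{k-1}(Z_{k-1})$ is within $\eta$ of the infimum over all such sets.

We claim that $Z_0\neq\emptyset$. Write $Z_k\setminus Z_{k-1}=\bigsqcup_iW_i$, where $W_i$ is relatively open in $Z_k$ and lies in an open $k$-small set $O_i$. For $w\in W_i$, choose $\delta_w>0$ with $Z_k\cap B_{\delta_w}(w)\subset W_i$. The open sets
\[
O_i\cap\bigcup_{w\in W_i}B_{\delta_w/2}(w)
\]
are pairwise disjoint. Their union $U_k$ therefore has rank at most $h_k$ and components of diameter at most $1$, and it contains $Z_k\setminus Z_{k-1}$. If $Z_0$ were empty, $U_1,\dots,U_n$ would cover $K$, contrary to our assumption.

Pick $p_\eta\in Z_0$. Along a sequence $\eta\to0$, the points $p_\eta$ converge to some $p=\pi(x)\in K$. Put
\[
r_k=r_k(x),\qquad s_k=\frac{r_k}{4n},\qquad t_0=0,\qquad t_k=s_1+\dots+s_k\leq\frac{r_k}4.
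\]
Take $\eta$ in the sequence with $d(p_\eta,p)<r_1/4$, and write $B_t=B_t(p_\eta)$ and $\Sigma_t=\Sigma_t(p_\eta)$.

For $0<t\leq t_k$, the ball $B_t$ lies in $B_{r_k/2}(p)$ and so is $k$-small. Hence $(Z_{k-1}\setminus B_t)\cup(Z_k\cap\Sigma_t)$ is $k$-separating in $Z_k$: its complement is the disjoint union of $Z_k\cap B_t$ and the sets $W_i\cap\{d(p_\eta,\cdot)>t\}$. By the choice of $Z_{k-1}$,
\begin{equation}\label{eq-minimal}
\HH^{k-1}(Z_{k-1}\cap B_t)\leq\HH^{k-1}(Z_k\cap\Sigma_t)+\eta .
\end{equation}

Let $a_k=\HH^k(Z_k\cap\{d(p_\eta,\cdot)\leq t_k\})$, so that $a_0=1$. Integrating \eqref{eq-minimal} over $t\in(t_{k-1},t_k)$ and using \eqref{eq-coarea}, we get $a_k\geq s_k(a_{k-1}-\eta)$. Since $s_k\leq1$, it follows that
\[
\HH^n(B_{1/2}(p))\geq a_n\geq s_1\cdots s_n-n\eta .
\]
Letting $\eta\to0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-macro}]
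Suppose that the cover does not exist, and let $x$ be given by Proposition \ref{prop-point}. Put $p=\pi(x)$, $r_k=r_k(x)$ and $r_{n+1}=\frac12$. All constants depend only on $n$ and $m$. For $1\leq k\leq n$ we have
\[
|S_x(r_{k+1})|\geq c\Big(\frac{r_{k+1}}{r_k}\Big)^{k+m}|S_x(r_k)|.
\]
This is trivial if $r_k=\frac12$. Otherwise it follows from Lemma \ref{lem-radii} and Lemma \ref{lem-count} (4). Multiplying these $n$ inequalities gives
\[
|S_x(\tfrac12)|\geq\frac{c}{r_1^m\cdot r_1r_2\cdots r_n}.
\]
By Lemma \ref{lem-count} (2) and Proposition \ref{prop-point},
\[
\vol(B_1(x))\geq|S_x(\tfrac12)|\vol(B_{1/2}(p))\geq c\,r_1^{-m},\qquad\vol(B_1(p))\geq c\,r_1^n .
\]
Thus $\vol(B_1(p))^m\vol(B_1(x))^n\geq c$. This contradicts \eqref{eq-thin} if $\eps(n,m)<c$.
\end{proof}

\begin{remark}\label{rem-margulis}
The Margulis lemma itself is false under a bound on $V(M,g)$. For $n\geq3$, fix a bouquet of two arbitrarily short circles in $\mathbb R^{n+1}$, and let $M$ be the boundary of a thin regular neighborhood of it. Then $\pi_1(M)$ is a non-abelian free group and $\diam(M)$ is small. As the thickness tends to zero, $\vol(M)\to0$ while the number of fundamental domains meeting a unit ball stays bounded, so $V(M,g)\to0$. The same example shows that asphericity is needed in Theorem \ref{thm-almostflat}.
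\end{remark}

\section{Conformal regularization and the critical isolation theorem}\label{sec-4}

The proof of Theorem \ref{thm-conformal} has two parts. We first obtain a Bakry--\'Emery bound by a conformal change (Lemma \ref{lem-conformal}), and then derive a bound on the volumes of balls (Proposition \ref{prop-volume}).

In \cite{CMT}, a Kato bound on $\Ric_-$ is converted into a curvature-dimension condition with finite dimension. At the critical exponent we obtain only the infinite dimensional condition, and we have no bound on the potential. What we retain is an upper bound on its Laplacian.

\begin{lemma}\label{lem-conformal}
Let $(M,g)$ be a closed $n$-manifold, $n\geq3$, and let $\delta>0$. There is a smooth $\Iso(M,g)$-invariant function $w$ such that $\hat g=e^{2w}g$ and $f=(n-2)w$ satisfy
\begin{gather*}
\Ric_{\hat g}+\Hess_{\hat g}f\geq-\hat g,\qquad\Delta_{\hat g}f\leq n-2,\\
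\vol(M,\hat g)\leq\int_M\Ric_-^{n/2}\,d\vol_g+\delta .
\end{gather*}
\end{lemma}

\begin{proof}
Unmarked quantities refer to $g$. Choose a smooth function $\rho>\Ric_-$ with $\int\rho^{n/2}\leq\int\Ric_-^{n/2}+\delta$. After averaging, $\rho$ is $\Iso(M,g)$-invariant. Consider the equation
\begin{equation}\label{eq-u}
\Delta u=(n-2)\big(u^{\frac n{n-2}}-\rho u\big).
\end{equation}
The positive constants $(\min\rho)^{(n-2)/2}$ and $(\max\rho)^{(n-2)/2}$ are a subsolution and a supersolution. Monotone iteration therefore gives a smooth positive invariant solution $u$. Define $w$ by $u=e^{(n-2)w}$. Integrating \eqref{eq-u} and using H\"older's inequality,
\[
\vol(M,\hat g)=\int u^{\frac n{n-2}}=\int\rho u\leq\Big(\int\rho^{n/2}\Big)^{\frac2n}\vol(M,\hat g)^{\frac{n-2}n}.
\]
This is the volume bound.

In terms of $w$, equation \eqref{eq-u} reads $\Delta w+(n-2)|dw|^2=e^{2w}-\rho$. Hence $\Delta_{\hat g}w=1-\rho e^{-2w}\leq1$. The formulas for a conformal change are
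\begin{align*}
\Ric_{\hat g}&=\Ric-(n-2)(\Hess w-dw\otimes dw)-\big(\Delta w+(n-2)|dw|^2\big)g,\\
\Hess_{\hat g}w&=\Hess w-2\,dw\otimes dw+|dw|^2g .
\end{align*}
Together they give
\[
\Ric_{\hat g}+\Hess_{\hat g}f=(\Ric+\rho g)+(n-2)\big(|dw|^2g-dw\otimes dw\big)-\hat g\geq-\hat g.\qedhere
\]
\end{proof}

The next proposition is a static analogue of Bamler's upper volume bound for Ricci flows \cite{Ba}. The way the dimension enters, through \eqref{eq-fisher} and \eqref{eq-evolution}, is taken from his work.

\begin{proposition}\label{prop-volume}
Let $(M,g)$ be a closed $n$-manifold, and let $f\in C^\infty(M)$ satisfy $\Ric+\Hess f\geq-g$ and $\Delta f\leq\Lambda$. Then $V(M,g)\leq C(n)e^{\Lambda}$.
\end{proposition}

\begin{proof}
We use the notation of Section \ref{subsec-heat}. The entropy
\[
E(x,t)=-\int_{\widetilde M}q_t(x,y)\log q_t(x,y)\,dy
\]
is invariant under deck transformations, so it descends to $M\times(0,\infty)$. We first show that $E(x,1)\leq C(n)$.

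Let $e\in T_x\widetilde M$ be a unit vector. By \eqref{eq-poincare}, for every $\phi\in C_c^\infty(\widetilde M)$,
\[
\Big(\int\partial_eq_t(x,y)\,\phi(y)\,dy\Big)^2\leq\frac1{1-e^{-2t}}\int\phi(y)^2q_t(x,y)\,dy .
\]
By duality in $L^2(q_t(x,y)\,dy)$, and after summing over an orthonormal basis,
\begin{equation}\label{eq-fisher}
\int\frac{|\nabla_xq_t|^2}{q_t}\,dy\leq\frac n{1-e^{-2t}}\leq\frac n{2t}+n .
\end{equation}
Since $(\partial_t-L_x)q_t=0$, the chain rule gives
\begin{equation}\label{eq-evolution}
(\partial_t-L)E=\int\frac{|\nabla_xq_t|^2}{q_t}\,dy\leq\frac n{2t}+n .
\end{equation}
By the maximum principle on $M$, the function $\max_xE(x,t)-\frac n2\log t-nt$ is non-increasing in $t$.

To bound it for small $t$, fix $x$ and let $r=d(x,\cdot)$. By Laplacian comparison, $Lr^2\leq2n+1+C_1r^2$ in the sense of distributions, where $C_1$ depends on $(M,g,f)$ but not on $x$. By Gronwall's inequality and Bishop's inequality, there is $t_0=t_0(M,g,f)>0$ such that for all $t\leq t_0$ and all $x$,
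\[
\int r^2q_t\,dy\leq(2n+2)t,\qquad\int e^{-r^2/t}\,dy\leq2(\pi t)^{n/2}.
\]
For such $t$, Jensen's inequality gives
\[
E(x,t)-(2n+2)\leq\int q_t\log\frac{e^{-r^2/t}}{q_t}\,dy\leq\log\big(2(\pi t)^{n/2}\big).
\]
Thus $E(x,t)-\frac n2\log t\leq C(n)$ for $t\leq t_0$. By the monotonicity above, $E(x,1)\leq C(n)$.

Now fix $x$ and let $\phi=q_1(x,\cdot)$, so that $P_1(\log\phi)(x)=-E(x,1)$. By \eqref{eq-harnack},
\[
P_1\phi\geq e^{-E(x,1)-1}\geq c(n)\qquad\text{on }B_1(x).
\]
On the other hand, integration by parts gives
\[
\frac d{dt}\int P_t\phi\,dy=\int(\Delta f)\,P_t\phi\,dy\leq\Lambda\int P_t\phi\,dy .
\]
Since $\int\phi\,dy=1$, we conclude that $c(n)\vol(B_1(x))\leq\int P_1\phi\,dy\leq e^\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-conformal}]
Apply Proposition \ref{prop-volume} with $\Lambda=n-2$ to the pair $(\hat g,f)$ of Lemma \ref{lem-conformal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-critical}]
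Let $\eps(n)=\frac12\eps(n,1)V_n^{-n}$, and take $\hat g$ from Theorem \ref{thm-conformal} with $\delta=\eps(n)$. Then $\vol(M,\hat g)\,V(M,\hat g)^n\leq\eps(n,1)$. Theorem \ref{thm-macro}, applied to the universal cover of $(M,\hat g)$ with $K=M$ and $m=1$, gives the sets $U_k$. Their components cover $M$ with multiplicity at most $n$, so $\|M\|=0$ by Theorem \ref{thm-amenable}.
\end{proof}

\section{Collapsing, symmetry and rigidity}\label{sec-5}

We first show that a nilpotent cover allows one to collapse. The construction is a smooth form of the one used by Babenko--Sabourau \cite{BaS}, to whom the statement on entropy is due. Recall that the minimal volume entropy of $M$ is the infimum of $\operatorname{ent}(g)\vol(M,g)^{1/n}$, where $\operatorname{ent}(g)$ is the exponential volume growth rate of $\widetilde M$.

\begin{lemma}\label{lem-collapse}
If a closed $n$-manifold $M$ has a nilpotent cover, then there are constants $C,b>0$ and metrics $g_t$, $0<t\leq1$, with $\vol(M,g_t)\leq Ct$ and $V(M,g_t)\leq Ct^{-b}$. Moreover, the minimal volume entropy of $M$ is zero.
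\end{lemma}

\begin{proof}
Finitely many components $O_j$ of the sets of the nilpotent cover form a cover of $M$ of multiplicity at most $n$. Let $\phi_j$ be a subordinate smooth partition of unity. Fix a metric $g$ and put
\[
g_t=(2n)^2\sum_jd\phi_j\otimes d\phi_j+t^2g .
\]
At each point at most $n$ of the $\phi_j$ are non-zero, the others have zero differential, and $\sum_jd\phi_j=0$. So the first term has rank at most $n-1$, and $\vol(M,g_t)\leq Ct$.

Let $x\in\widetilde M$ and choose $j$ with $\phi_j(\pi(x))\geq\frac1n$. A path from $x$ of $g_t$-length less than $1$ has $g$-length at most $1/t$, and it projects into the compact set $K_j=\{\phi_j\geq\frac1{2n}\}\subset O_j$. After a deck transformation, we may assume that $x$ lies in a fixed component of $\pi^{-1}(O_j)$. The stabilizer $H$ of this component is virtually nilpotent. The part of $\pi^{-1}(K_j)$ in this component is $HF$ for a fixed compact set $F$, and we may assume that $x\in F$.

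The set $S=\{\gamma\in H:d_g(F,\gamma F)\leq1\}$ is finite, and the path ends in $S^{\lceil1/t\rceil}F$. Since $H$ has polynomial growth, the unit $g_t$-ball at $x$ is covered by $Ct^{-b}$ translates of $F$, for some $b>0$. As $g_t\leq g_1$, this proves the bound on $V(M,g_t)$.

For the same reason, $F$ is covered by a number of $g_t$-balls of radius $\frac14$ that is bounded independently of $t$. So every unit ball in $(\widetilde M,g_t)$ is covered by $Ct^{-b}$ balls of radius $\frac14$. Iterating, we get $\operatorname{ent}(g_t)\leq2\log(Ct^{-b})$. Hence $\operatorname{ent}(g_t)^n\vol(M,g_t)\to0$ as $t\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-equivalent}]
(1)$\Rightarrow$(2): Take the metrics of Lemma \ref{lem-collapse} with $t\to0$, and $A=b+1$.

(2)$\Rightarrow$(3): Take $m>nA$ and $g=g_i$ for large $i$.

(3)$\Rightarrow$(1): Apply Theorem \ref{thm-macro} with $X=\widetilde M$ and $K=M$.
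\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-vanishing}]
By Theorem \ref{thm-critical} or Theorem \ref{thm-macro}, $M$ has a nilpotent cover. Now apply Theorem \ref{thm-amenable} and Lemma \ref{lem-collapse}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-hurwitz}]
Let $F\leq\Iso(M,g)$ be a finite subgroup, and let $G\leq\Iso(\widetilde M)$ be the group of all lifts of its elements. Then $G$ is discrete and $\widetilde M/G=M/F$ has volume $\vol(M,g)/|F|$. Suppose that
\[
|F|\geq\eps(n,1)^{-1}V(M,g)^n\vol(M,g).
\]
Then Theorem \ref{thm-macro} covers $M/F$ by $n$ open sets of finite rank. Their preimages in $M$ form a nilpotent cover, since the stabilizers in $\pi_1(M)$ are subgroups of those in $G$. This is a contradiction.

A compact Lie group whose finite subgroups have bounded order is finite, so the first bound follows. For the second, apply the first to the metric $\hat g$ of Theorem \ref{thm-conformal}, use $\Iso(M,g)\leq\Iso(M,\hat g)$, and let $\delta\to0$.
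\end{proof}

It remains to treat the almost homogeneous case, where the non-collapsed point is supplied by asphericity.

\begin{proof}[Proof of Theorem \ref{thm-almostflat}]
Let $D=\diam(M,g)$ and $G=\pi_1(M)$. By Theorem \ref{thm-aspherical} (1), $V(M,g)\geq c(n)$, so $D\leq\frac16$ if $\eps(n)$ is small. By the same theorem, there is $x\in\widetilde M$ with $\vol(B_D(x))\geq c(n)D^n$. By Lemma \ref{lem-count} (1), $G$ is generated by $S_x(3D)$.

Suppose that $\rank(G)\geq n+1$. Then Lemma \ref{lem-count} (2), (4) and (3) give, in this order,
\begin{align*}
V(M,g)&\geq|S_x(\tfrac12)|\vol(M,g)\geq c\,D^{-n-1}|S_x(3D)|\vol(M,g)\\
&\geq c\,D^{-n-1}\vol(B_D(x))\geq c(n)D^{-1}.
\end{align*}
This is impossible if $\eps(n)<c(n)$. Therefore $G$ is virtually nilpotent, and Theorem \ref{thm-aspherical} (2) applies.
\end{proof}

\end{document}
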